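\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\dv}{div}

\title{The Allen--Cahn equation with random initial condition and the fate of a mosaic of hybrid zones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We start the Allen--Cahn equation, in any dimension $d\geq2$, from independent random phases on the cells of a grid. We prove that the phase which is initially in the majority almost surely takes over, however slight that majority is. This is the continuum counterpart of the conjecture that zero-temperature Glauber dynamics has critical density $1/2$. We then deduce a result for the spatial $\Lambda$-Fleming-Viot process with selection against heterozygotes. The proofs combine the symmetry of majority voting, a sharp threshold on planar slices, and a weighted energy that detects instability as well as dissipation.
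\end{abstract}

\tableofcontents

\section{Introduction}

The main result of this paper, Theorem~\ref{thm:main} in Section~\ref{sec:AC}, determines which phase eventually prevails when
\begin{equation}\label{AC}
\frac{\partial v}{\partial t}=\Delta v+f(v),\qquad f(v)=v(1-v)(2v-1),
\end{equation}
is started from a random patchwork of its two stable states. In population genetics, $v$ is the frequency of an allele $a$ whose homozygote is exactly as fit as that of the other allele $A$, while heterozygotes are less fit. The narrow regions in which both alleles are common are called \emph{hybrid zones}.

\citet{EFP} represented solutions of \eqref{AC} by majority voting on a ternary branching Brownian motion. They used this to show that a smooth hybrid zone follows mean curvature flow, even in the presence of weak genetic drift. \citet{HD} treated other particle systems, and \citet{HL} continued the convergence past singularities. These results begin with a given macroscopic interface and follow it for a bounded macroscopic time. In nature, however, two forms often meet in a mosaic of patches \citep{HR}, and one wants to know the final outcome. Our question is: if neither homozygote is fitter, does the commoner allele always win?

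The difficulty is that allele frequency is not conserved, and curvature flow pays no attention to it. If a sparse system of walls of type $A$ encloses large cells of type $a$, then it is the cells that shrink. In dimension three and higher, both types percolate in a nearly balanced random mosaic. The interface is then an infinite sponge, which passes through infinitely many singularities and could conceivably settle on one of the many non-constant stationary solutions of \eqref{AC}.

In physics this is the problem of phase ordering after an off-critical quench; see \citet{Bray}. Its best known form concerns zero-temperature Glauber dynamics on $\Z^d$, which is majority voting on a lattice. There it is conjectured that, for $d\geq2$, any initial density of plus spins above $1/2$ leads to fixation at plus. \citet{FSS} proved fixation for densities close to $1$, and \citet{Morris} showed that the critical density tends to $1/2$ as $d\to\infty$. In one dimension the statement is false \citep{Arratia}. For the Allen--Cahn equation with random initial condition, \citet{HLR} and \citet{GRZ} describe the early evolution, in suitable scaling limits. We know of no earlier result that gives the behaviour as $t\to\infty$ for densities close to $1/2$.

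\subsection{The Allen--Cahn equation with random initial condition}\label{sec:AC}

Fix $d\geq2$ and $h>0$. Under $\P_p$, let $(\xi_i)_{i\in\Z^d}$ be independent Bernoulli variables with mean $p$, and let $v$ solve \eqref{AC} with
\begin{equation}\label{data}
v(0,x)=\xi_i\qquad\text{for $x$ in the \emph{cell} }h\big(i+[-\tfrac12,\tfrac12)^d\big).
\end{equation}
A selection coefficient in front of $f$ can be absorbed into $h$ by scaling, so it is not restricted.

\begin{theorem}\label{thm:main}
Let $d\geq2$, $h>0$ and $p>1/2$. There exist $c,C\in(0,\infty)$ such that, for all $T\geq1$,
\[
\P_p\Big[v(t,x)\geq1-e^{-t^c}\ \text{ for all }t\geq T\text{ and }|x|\leq t^{1/2+c}\Big]\geq1-CT^{-c}.
\]
In particular, the following hold almost surely as $t\to\infty$.
\begin{enumerate}
\item If $p>1/2$, then $v(t,\cdot)\to1$ locally uniformly.
\item If $p<1/2$, then $v(t,\cdot)\to0$ locally uniformly.
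\item If $p=1/2$, then neither of these occurs.
\end{enumerate}
\end{theorem}

The proof has two steps. In the first we look at two-dimensional slices of $\R^d$. When $p=1/2$, symmetry and planar duality show that each type crosses a square with probability at least $1/2$, at every time and on every scale. A sharp threshold argument then shows that when $p>1/2$ the minority patches in a typical slice are small, uniformly in time. Crossing arguments of this kind were applied to planar majority dynamics at a fixed time by \citet{AmB} and \citet{AlB}.

The second step is deterministic. An interface whose slices are small must be strongly curved. It may nonetheless be stationary, so the usual energy need not decrease. We therefore weight the energy by a negative power of the derivative of the solution with respect to its initial condition. The weighted energy decreases at a rate that controls the whole second fundamental form of the interface, rather than just its mean curvature. This is a parabolic relative of the stability inequality of \citet{SZ}. It needs no regularity theory and no bound on the number of sheets, which is why it works in every dimension.

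\subsection{Mosaics in the presence of genetic drift}

We use the model of \citet{EFP} with a single radius of event. Space and time are measured in the units of \eqref{AC}.

\begin{defn}[SLFVS]
Let $u,s\in(0,1]$ and put $\rho=\sqrt{(d+2)s}$. Events occur at the points of a Poisson process on $\R_+\times\R^d$ with intensity $(su|B_\rho|)^{-1}$. At an event $(t,x)$, let $\bar w$ be the mean of $w_{t-}$ over the ball $B_\rho(x)$.
\begin{enumerate}
\item With probability $1-s$, let $\alpha$ be a Bernoulli variable with mean $\bar w$. Otherwise let $\alpha$ be the majority of three independent such variables.
\item Set $w_t=(1-u)w_{t-}+u\alpha$ on $B_\rho(x)$.
\end{enumerate}
\end{defn}

\begin{theorem}\label{thm:slfvs}
Let $p>1/2$, and start the SLFVS from the mosaic \eqref{data}.
\begin{enumerate}
\item For all $u$, $s$ and $t$, we have $\E_p[w_t(x)]\geq p$ for almost every $x$.
\item Let $w^n$ have parameters $u_n,s_n$, with $\delta_n=s_n+u_n\log(1/s_n)\to0$. If $t_n\to\infty$ and $t_n=o(\log(1/\delta_n))$, then the average of $\E_p[w^n_{t_n}(x)]$ over a cell tends to $1$.
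\end{enumerate}
\end{theorem}

In the scaling of \citet{EFP}, $\delta_n$ decays like a power of $n$, and a fixed macroscopic time corresponds to $t_n\asymp\varepsilon_n^{-2}=o(\log n)$. In that regime, then, the minority allele of a fine mosaic is lost instantly on the macroscopic time scale.

\begin{remark}
We do not prove that the majority fixes when $u$ and $s$ are held constant; in that case we have only the first part of Theorem~\ref{thm:slfvs}. Nor do we settle the lattice conjecture. The proof of Theorem~\ref{thm:main} uses the fact that all the randomness lies in the initial condition.
\end{remark}

We prove Theorem~\ref{thm:main} in Section~\ref{sec:main} and Theorem~\ref{thm:slfvs} in Section~\ref{sec:slfvs}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Throughout, solutions of \eqref{AC} take values in $[0,1]$, and a dot denotes $\partial/\partial t$. The positive constants $c$ and $C$ may change from line to line. They depend only on $d$, $h$, $p$ and the fixed exponents introduced below.

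\subsection{Comparison and a gradient estimate}

The solution is an increasing function of its initial condition, and if $v$ is a solution then so is $1-v$. These are the monotonicity and the symmetry of majority voting. Since $-1\leq f'\leq\frac12$ on $[0,1]$, any two solutions satisfy
\begin{align}
(\tilde v-v)_+(t)&\leq e^{t/2}e^{t\Delta}(\tilde v-v)_+(0),\label{upper}\\
(\tilde v-v)(t)&\geq e^{-t}e^{t\Delta}(\tilde v-v)(0)\qquad\text{if }\tilde v(0)\geq v(0).\label{lower}
\end{align}
One unit of time after the start, all derivatives of a solution are bounded by constants depending only on $d$ and the order.

Suppose that $0<v<1$. Following \citet{Ilmanen}, we use the variable in which the standing wave is linear. Set
\[
r=\log\frac v{1-v},\quad \chi=v(1-v),\quad m=1-2v,\quad Q=1-|\nabla r|^2,\quad P=\chi Q,
\]
and
\[
\cL=\Delta+2m\nabla r\cdot\nabla=\chi^{-2}\dv(\chi^2\nabla\,\cdot\,).
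\]
Then $\nabla v=\chi\nabla r$, $f=-m\chi$ and $m^2=1-4\chi$. Direct calculation gives
\begin{align}
\dot r&=\Delta r-mQ,\label{eqr}\\
\dot Q&=\cL Q+2|\nabla^2r|^2-4|\nabla r|^2P,\label{eqQ}\\
\dot\chi&=\Delta\chi-\chi(1-4\chi)+2|\nabla v|^2.\label{eqchi}
\end{align}
Combining the last two equations, the terms in $\nabla Q$ cancel and
\begin{equation}\label{eqP}
\dot P=\Delta P+2\chi|\nabla^2r|^2-(1-2\chi)P+2P^2.
\end{equation}
The next lemma is a gradient estimate of the type due to \citet{Modica} and, for general initial conditions, \citet{Soner}.

\begin{lemma}\label{lem:grad}
Let $\epsilon(t)=\frac14(e^{t/2}-1)^{-1}$. For $t>0$ we have $P\geq-\epsilon(t)$. Equivalently, $|\nabla v|^2\leq\chi^2+\epsilon(t)\chi$.
\end{lemma}

\begin{proof}
By \eqref{eqP}, wherever $y=-P$ is positive it satisfies $\dot y\leq\Delta y-\frac12y-2y^2$. The function $\epsilon$ solves $\dot\epsilon=-\frac12\epsilon-2\epsilon^2$. On the ball $B_R$, the function $\psi=(2d+12)R^2(R^2-|x|^2)^{-2}$ satisfies $\Delta\psi\leq2\psi^2$. Hence $\epsilon(t-t')+\psi(x)$ is a supersolution that is infinite on the parabolic boundary of $(t',\infty)\times B_R$, and so it dominates $y$. Let $R\to\infty$ and $t'\downarrow0$.
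\end{proof}

In particular $|\nabla v|\leq v+\epsilon/2$. Put $v_*=\frac14e^{-2h}$. There is therefore $t_0=t_0(h)$ such that, for $t\geq t_0$,
\begin{equation}\label{harnack}
v(t,x)\geq\tfrac12\ \text{ and }\ |y-x|\leq2h\quad\Longrightarrow\quad v(t,y)\geq v_*.
\end{equation}

\subsection{Majority circuits in planar slices}

A \emph{slice} is an affine plane parallel to two of the coordinate axes. We write its points as $x=(x',z)$, with $x'\in\R^2$ varying and $z\in\R^{d-2}$ fixed. When $d=2$ there is just one slice.

Fix a slice and a time $t\geq t_0$. Call an edge of the grid $h\Z^2$ in the slice \emph{open} if $v(t,\cdot)\geq v_*$ along it. Let $S_n=h[-n,n]^2$. Write $A(n,n')$ for the event that there is an open circuit in $S_{n'}\setminus S_n$ surrounding $S_n$.

\begin{prop}\label{prop:circuit}
For each $p_1\in(\frac12,1)$ there exist $\alpha>0$ and $C<\infty$ such that, for all slices, all $t\geq t_0$ and all $n\geq1$,
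\[
\P_{p_1}[A(n,11n)]\geq1-Cn^{-\alpha}.
\]
\end{prop}

We use two known results. The first is the Russo--Seymour--Welsh theorem of \citet[Theorem~1]{KST}.

\smallskip\noindent
\emph{For each $\varrho\geq1$ there is an increasing homeomorphism $\psi_\varrho$ of $[0,1]$ with the following property. Take a positively associated bond percolation on $\Z^2$ that is invariant under the symmetries of $\Z^2$, and any $n\geq1$. If $[-n,n]\times[-\varrho n,\varrho n]$ is crossed from left to right with probability $\pi$, then $[-\varrho n,\varrho n]\times[-n,n]$ is crossed from left to right with probability at least $\psi_\varrho(\pi)$.}
\smallskip

For the second, let $A$ be an increasing event of the $\xi_i$, and define the influences
\[
I_i(A)=\P_p[A\mid\xi_i=1]-\P_p[A\mid\xi_i=0]=\frac{\operatorname{Cov}_p(\mathbf 1_A,\xi_i)}{p(1-p)}.
\]
For $p\in[\frac12,p_1]$, Russo's formula and the inequality of \citet{Tal} give
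\begin{equation}\label{tal}
\frac{d}{dp}\P_p[A]\geq\sum_iI_i(A)\geq c\,\P_p[A]\big(1-\P_p[A]\big)\log\frac1{\sup_iI_i(A)}.
\end{equation}
This remains true, with the lower right derivative, when $A$ depends on infinitely many of the $\xi_i$. For the first inequality, increase $p$ in only finitely many coordinates. For the second, apply Talagrand's inequality for functions (his Theorem~1.5) to the conditional expectation of $\mathbf 1_A$ given finitely many coordinates, and pass to the limit.

\begin{proof}[Proof of Proposition~\ref{prop:circuit}]
First take $p=1/2$. By planar duality, one of the following holds in $S_n$:
\begin{itemize}
\item the grid points with $v\geq\frac12$ contain a left--right path with axial or diagonal steps;
\item the grid points with $v<\frac12$ contain a top--bottom path with axial steps.
\end{itemize}
The law of $v$ is invariant under $v\mapsto1-v$ and under a quarter turn of the slice. So the first alternative has probability at least $\frac12$. By \eqref{harnack}, it implies an open left--right crossing of $S_n$.

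The open edges are invariant in law under the symmetries of $h\Z^2$. They are positively associated, by Harris' inequality, because they are increasing functions of $\xi$. We apply the Russo--Seymour--Welsh theorem with $\varrho=8$ and combine four crossings to obtain
\begin{equation}\label{rsw}
\P_{1/2}[A(4n,8n)]\geq\psi_8(\tfrac12)^4>0.
\end{equation}

To use \eqref{tal} we need small influences. We obtain them by comparing an event with its translates, a device that appears in \citet{DRT}. For $0\leq k\leq3n$, let $A_k=A(4n-k,8n+k)$. These events increase with $k$. Let $M=\lfloor\sqrt n\rfloor$. If $M\leq k\leq 3n-M$, then the translate of $A_k$ by $hy$, for $y\in\{-M,\dots,M\}^2$, contains $A_{k-M}$ and is contained in $A_{k+M}$. Regard $y$ as an element of $\Z^d$ parallel to the slice. The covariance formula for influences then gives
\[
|I_i(A_k)-I_{i+y}(A_k)|\leq C\pi_k(p),\qquad\text{where }\pi_k(p)=\P_p[A_{k+M}\setminus A_{k-M}].
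\]
By Bessel's inequality, $\sum_iI_i(A_k)^2\leq C$. Averaging over $y$ and using Cauchy--Schwarz,
\[
\sup_iI_i(A_k)\leq C/M+C\pi_k(p).
\]

For $k=M,3M,\dots,(2M-1)M$ the events $A_{k+M}\setminus A_{k-M}$ are disjoint. So one of these values of $k$ has $\int_{1/2}^{p_1}\pi_k\,dp\leq1/M$. For this $k$, we have $\sup_iI_i(A_k)\leq C/M$ for all $p$ in a subset of $[\frac12,p_1]$ of at least half its length.

By \eqref{tal}, for large $n$ the increasing function $\log\big(\P_p[A_k]/(1-\P_p[A_k])\big)$ grows by at least $c\log n$ between $\frac12$ and $p_1$. Its initial value is bounded below, by \eqref{rsw}. Since $A_k\subseteq A(n,11n)$, the result follows.
\end{proof}

\subsection{Small minority patches cannot persist}\label{sec:det}

This subsection is deterministic. Fix $\gamma\in(0,\frac18]$. For large $T$, set
\[
\ell=T^{1/2-\gamma},\qquad R=T^{1/2+\gamma}.
\]

\begin{defn}\label{def:good}
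Let $v$ be a solution of \eqref{AC}. A slice is \emph{good} at time $t$ if, within that slice, every connected component of $\{v(t,\cdot)<v_*/2\}$ that meets $[-R,R]^2$ has diameter at most $\ell$.

Tile $\R^{d-2}$ by cubes of side $\ell$. A time $t$ is \emph{good} if, for each pair of axes and each cube meeting $[-R,R]^{d-2}$, the values of $z$ that give good slices fill at least half of the cube. When $d=2$, this means simply that the plane is good.
\end{defn}

A solution may have only good times and yet be an unstable stationary state. We therefore consider a family of solutions.

\begin{prop}\label{prop:det}
Fix $K<\infty$, and let $T$ be sufficiently large. Let $I$ be an interval of length at least $T^{-K}$. Let $g$ be a measurable function such that the functions $g+\eta$, $\eta\in I$, take values in a compact subset of $(0,1)$. Let $v^\eta$ solve \eqref{AC} for $t\geq1$, with $v^\eta(1,\cdot)=g+\eta$.

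Suppose that, for every $\eta\in I$, the times in $[T,4T]$ that are not good for $v^\eta$ have measure at most $T/2$. Then there exists $\eta\in I$ such that
\[
v^\eta(t,x)\geq1-e^{-T^{\gamma/2}}\qquad\text{for }t\in[2T,4T]\text{ and }|x|\leq T^{1/2+\gamma/2}.
\]
\end{prop}

We first introduce the weighted energy. Fix $\eta$, drop it from the notation, and put
\[
j=\partial_\eta r=\chi^{-1}\partial_\eta v,\qquad\Lambda=\log j.
\]
On $[2,4T]\times\R^d$, the functions $\chi$ and $j$ are bounded above and bounded away from zero, and they have bounded derivatives. These bounds may depend on $T$ and $g$; we use them only to justify the maximum principle and integration by parts. Differentiating \eqref{eqr} in $\eta$ gives $\dot j=\cL j+2Pj$, and so
\begin{equation}\label{eqL}
\dot\Lambda=\cL\Lambda+|\nabla\Lambda|^2+2P.
\end{equation}
By \eqref{lower}, $\partial_\eta v\geq e^{-1}$ at time $2$, so that $j\geq1$ at that time. Lemma~\ref{lem:grad} gives $P\geq-\epsilon(t-1)$. The maximum principle now yields
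\begin{equation}\label{jlow}
j\geq\exp\Big(-2\int_1^\infty\epsilon\Big)\geq\tfrac13\qquad\text{for }t\geq2.
\end{equation}

For a constant $\theta\in(0,1/160]$, to be chosen below, define
\[
\omega=e^{-|x|/\sqrt T},\qquad\varphi=\omega j^{-\theta},\qquad q=\nabla\log\varphi=\nabla\log\omega-\theta\nabla\Lambda,
\]
\[
b=1-\big(\tfrac12+\tfrac\theta3\big)Q=\big(\tfrac12-\t\frac{\theta}{3}\big)+\big(\tfrac12+\tfrac\theta3\big)|\nabla r|^2,\qquad G=|\nabla^2r|,\qquad L=|\nabla\Lambda|,
\]
where $G$ is the Hilbert--Schmidt norm. With integrals taken over $\R^d$, set
\[
E=\int\varphi\chi^2,\qquad Y=\int\varphi\chi^2b,\qquad\cZ=\int\varphi\Big\{\dot v^2+\chi^2\big(G^2+L^2+P_+\big)\Big\}.
\]
Near the interface, $G$ measures its second fundamental form. The quantity $Y$ is a small modification of the Allen--Cahn energy, weighted by $\varphi$.

From now on $t\in[T,4T]$. We write $\epsilon$ for $\epsilon(T-1)$, and $\cN$ for any quantity bounded by $Ce^{-cT^\gamma}$. By \eqref{jlow}, $\varphi\leq3\omega$. Hence $\int\varphi\leq CT^{d/2}$, and both $\epsilon\int\varphi$ and the integral of $\varphi$ outside $[-R,R]^d$ are $\cN$. We also have
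\begin{equation}\label{bbounds}
b\geq0.49,\qquad|\nabla r|^2\leq2b,\qquad0.49\,E\leq Y\leq E+\cN,
\end{equation}
where the last inequality uses $b\leq1+Q_-$ and $\chi Q_-\leq\epsilon$.

The proposition rests on two lemmas, whose proofs we postpone to Sections~\ref{sec:diss} and~\ref{sec:poinc}.

\begin{lemma}\label{lem:diss}
The constant $\theta$ can be chosen, independently of $T$, so that for $t\in[T,4T]$,
\[
\dot Y\leq-c\cZ+CY/T+\cN.
\]
\end{lemma}

\begin{lemma}\label{lem:poinc}
At every good time $t\in[T,4T]$ we have $E\leq C\ell^2\cZ+\cN$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:det}]
By the two lemmas and \eqref{bbounds},
\[
\dot Y\leq\big(C/T-c\ell^{-2}\mathbf 1_{\{t\text{ good}\}}\big)Y+\cN.
\]
The good times in $[T,2T]$ have measure at least $T/2$. Moreover $T/\ell^2=T^{2\gamma}$ and $Y(T)\leq CT^{d/2}$. Gronwall's inequality therefore gives $Y(t)\leq\cN$ for all $t\in[2T,4T]$, uniformly in $\eta$.

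Let $\Omega=[2T,4T]\times\{|x|\leq2T^{1/2+\gamma/2}\}$. On $\Omega$ we have $\omega\geq e^{-2T^{\gamma/2}}$, and so
\[
\int_I\int_\Omega\chi^2j^{-\theta}\leq\cN.
\]
This says that either there is no interface or the solution is extremely sensitive to $\eta$. The second possibility cannot hold for most $\eta$, because $v^\eta$ is bounded and increasing in $\eta$. Indeed,
\[
\int_I\int_\Omega\chi^2j\leq\int_\Omega\int_I\partial_\eta v\,d\eta\leq|\Omega|.
\]
By H\"older's inequality,
\[
\int_I\int_\Omega\chi^2\leq\Big(\int_I\int_\Omega\chi^2j^{-\theta}\Big)^{\frac1{1+\theta}}\Big(\int_I\int_\Omega\chi^2j\Big)^{\frac\theta{1+\theta}}\leq\cN.
\]
Since $|I|\geq T^{-K}$, some $\eta\in I$ has $\int_\Omega\chi^2\leq\cN$. As $\chi$ is uniformly Lipschitz in $(t,x)$, it follows that $\chi\leq\cN$ throughout $[2T,4T]\times\{|x|\leq T^{1/2+\gamma/2}\}$.

This set is connected, so either $v^\eta\leq\cN$ on all of it or $v^\eta\geq1-\cN$ on all of it. There is a good time in $[2T,4T]$. At that time $v^\eta\geq v_*/2$ at some point within distance $C\ell$ of the origin. So the second alternative holds.
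\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may suppose that $\frac12<p<1$. Put $p_1=\frac12(p+\frac12)$. Couple $\xi$ with a field $\underline\xi\leq\xi$ of density $p_1$, in such a way that the pairs $(\underline\xi_i,\xi_i)$ are independent. Let $\underline v\leq v$ be the corresponding solutions. Take $\alpha$ from Proposition~\ref{prop:circuit}, and set $\gamma=\min\{1/8,\alpha/(8d)\}$. Let $T$ be large.

\emph{Circuits for $\underline v$.} Let $n=\lfloor\ell/(40h)\rfloor$. Say that a slice is \emph{fenced} at time $t$ if, for $\underline v$, the translate of $A(n,11n)$ to every point of $nh\Z^2\cap[-2R,2R]^2$ occurs. In a fenced slice, every point of $[-R,R]^2$ is surrounded by a circuit of diameter at most $\ell$ on which $\underline v\geq v_*$. By Proposition~\ref{prop:circuit}, a given slice fails to be fenced at a given time with probability at most $CT^{4\gamma}\ell^{-\alpha}$.

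Define fenced times from fenced slices exactly as in Definition~\ref{def:good}. There are at most $CT^{2\gamma(d-2)}$ cubes to consider. By Markov's inequality, a given time fails to be fenced with probability at most
\[
CT^{2\gamma d}\ell^{-\alpha}\leq CT^{-\alpha/8}.
\]
By Markov's inequality again, with probability at least $1-CT^{-\alpha/8}$ the unfenced times in $[T,4T]$ have measure at most $T/2$.

\emph{Room between $\underline v$ and $v$.} Call cell $i$ \emph{new} if $\underline\xi_i=0$ and $\xi_i=1$. Cells are new independently, with probability $p-p_1$. Because $d\geq2$, a ball of radius $C_1\sqrt{\log T}$ contains at least $cC_1^2\log T$ cells. For $C_1$ large, therefore, with probability at least $1-C/T$ every point with $|x|\leq T^2$ is within $C_1\sqrt{\log T}$ of a new cell. On this event, \eqref{lower} gives a constant $K'$ such that
\begin{equation}\label{room}
v(1,x)-\underline v(1,x)\geq\kappa:=T^{-K'}\qquad\text{for }|x|\leq T^2.
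\end{equation}

\emph{Conclusion.} Suppose that both of these events occur. Let
\[
g=\min\{\underline v(1,\cdot),1-\kappa\},\qquad I=[\kappa/4,\kappa/2],
\]
and let $v^\eta$ be as in Proposition~\ref{prop:det}. By \eqref{room}, $\underline v\leq v^\eta\leq v$ at time $1$ on $\{|x|\leq T^2\}$. By \eqref{upper},
\[
\underline v-e^{-T}\leq v^\eta\leq v+e^{-T}\qquad\text{on }[1,4T]\times\{|x|\leq T\}.
\]
The first inequality shows that every fenced time is good for every $v^\eta$. Proposition~\ref{prop:det} and the second inequality then give
\[
v\geq1-2e^{-T^{\gamma/2}}\qquad\text{on }[2T,4T]\times\{|x|\leq T^{1/2+\gamma/2}\}.
\]
This holds with probability at least $1-CT^{-c}$. Summing over dyadic values of $T$, and reducing $c$, gives the estimate in the theorem and hence statement~1. Statement~2 follows on replacing $v$ by $1-v$.

Finally, take $p=1/2$. The events that $v\to1$ and that $v\to0$ locally uniformly are disjoint and have the same probability. Each is invariant under shifts of $\xi$, so by ergodicity that probability is $0$.
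\end{proof}

\subsection{Proof of Lemma~\ref{lem:diss}}\label{sec:diss}

We begin with a Hardy inequality, which controls the regions where $\chi$ is small. Take $T$ so large that $\epsilon\leq\frac18$. By \eqref{eqchi} and Lemma~\ref{lem:grad},
\[
\chi\Delta\chi\geq\chi m\dot v+\chi^2(1-6\chi-2\epsilon)\geq\chi^2\big(\tfrac12-6\chi\big)-\dot v^2.
\]
Let $\zeta$ be Lipschitz, with $\zeta$ and $\nabla\zeta$ decaying exponentially. Then
\[
\int\zeta^2\chi\Delta\chi=-\int\zeta^2|\nabla\chi|^2-2\int\zeta\chi\nabla\zeta\cdot\nabla\chi\leq\int\chi^2|\nabla\zeta|^2.
\]
Hence
\begin{equation}\label{hardy}
\frac12\int\zeta^2\chi^2\leq\int\Big(6\zeta^2\chi^3+\chi^2|\nabla\zeta|^2+\zeta^2\dot v^2\Big).
\end{equation}
We apply this with $\zeta=\sqrt\varphi\,Q_+$. Since $Q_+\leq1$ and $|\nabla Q_+|\leq2G$, we obtain
\begin{equation}\label{Psq}
\int\varphi P_+^2\leq C_0(\cZ+E/T),
\end{equation}
where $C_0$ is an absolute constant. In particular it does not depend on $\theta$.

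We now differentiate $Y$. Let $e=\frac12(|\nabla v|^2+\chi^2)$ be the usual energy density, so that $\chi^2b=e-\frac\theta3\chi^2Q$. From \eqref{AC} and \eqref{eqQ},
\begin{align*}
\dot e&=-\dot v^2+\dv(\dot v\nabla v),\\
\partial_t(\chi^2Q)&=2mP\dot v+\dv(\chi^2\nabla Q)+2\chi^2G^2-4\chi^2|\nabla r|^2P.
\end{align*}
Also $\dot\varphi=-\theta\varphi\dot\Lambda$. By \eqref{eqL} and an integration by parts,
\[
\int\dot\varphi\,\chi^2b=\theta\int\varphi\chi^2\Big(\nabla b\cdot\nabla\Lambda+b\,q\cdot\nabla\Lambda-bL^2-2bP\Big).
\]
Integrating the two divergence terms by parts and collecting, we find $\dot Y=\int\varphi(J_1+J_2+J_3)$, where
\begin{align*}
J_1&=-\dot v^2-\dot v\,\nabla v\cdot q-\tfrac{2\theta}3mP\dot v,\\
J_2&=\theta\chi^2\Big[-\tfrac23G^2-\big(\tfrac12+\tfrac{2\theta}3\big)\nabla Q\cdot\nabla\Lambda-(1+\theta)bL^2+\big(\tfrac13\nabla Q+b\nabla\Lambda\big)\cdot\nabla\log\omega\Big],\\
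J_3&=\theta\chi^2\big(\tfrac43|\nabla r|^2-2b\big)P.
\end{align*}
We bound these in turn, using \eqref{bbounds} and $|\nabla\log\omega|\leq T^{-1/2}$.

For the first, Young's inequality gives
\[
J_1\leq-\tfrac12\dot v^2+|\nabla v|^2|q|^2+\theta^2P^2
\leq-\tfrac12\dot v^2+4\chi^2b\big(\theta^2L^2+T^{-1}\big)+\theta^2\big(P_+^2+\epsilon^2\big).
\]

For the second, $|\nabla Q|\leq2|\nabla r|G\leq2\sqrt{2b}\,G$, so that
\[
\big(\tfrac12+\tfrac{2\theta}3\big)|\nabla Q|L\leq1.44\,G\sqrt b\,L\leq\tfrac35G^2+\tfrac78bL^2.
\]
Therefore
\[
J_2\leq\theta\chi^2\Big[-\tfrac1{15}G^2-\tfrac18bL^2+(G+\sqrt b\,L)\sqrt{b/T}\Big]
\leq\theta\chi^2\Big[-\tfrac1{20}(G^2+bL^2)+30b/T\Big].
\]

For the third, where $P\geq0$ we have $|\nabla r|\leq1$ and $2b\geq0.98+|\nabla r|^2$. There $\frac43|\nabla r|^2-2b\leq-\frac12$. Where $P<0$ we have $|P|\leq\epsilon$. Hence
\[
J_3\leq-\tfrac\theta2\chi^2P_++C\epsilon\chi^2b.
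\]

We add the three bounds. Since $4\theta^2\leq\theta/40$ and $b\geq0.49$, an application of \eqref{Psq} gives
\[
\dot Y\leq-\Big(\frac\theta{100}-C_0\theta^2\Big)\cZ+\frac CT\,Y+\cN.
\]
Choosing $\theta=\min\{1/160,1/(200C_0)\}$ completes the proof.\qed

\subsection{Proof of Lemma~\ref{lem:poinc}}\label{sec:poinc}

The idea is that a closed plane curve of diameter $\ell$ has length at most $\ell^2$ times the integral of its squared curvature. We first reduce $E$ to the area of a band of level sets on the minority side of the interface. We then use this fact in the good slices, and finally pass from the good slices to the others.

Fix a smooth, compactly supported $\beta_1:\R\to[0,1]$ that equals $1$ on $[-4,4]$. Let $\beta_2$ be a translate of $\beta_1$, so far to the left that $\beta_2(r)\neq0$ implies $v\leq v_*/4$. Whenever $r$ lies in the convex hull of the two supports we have $\chi\geq c$. For large $T$, Lemma~\ref{lem:grad} then also gives $|\nabla r|\leq2$ there. Put
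\[
\Sigma=\int\varphi\chi^2(G+|q|).
\]
By Cauchy--Schwarz,
\begin{equation}\label{Sigma}
\Sigma\leq C\sqrt{E\cZ}+E/\sqrt T.
\end{equation}

\emph{Step 1: reduction to a band of level sets.} Apply \eqref{hardy} with $\zeta=\sqrt\varphi$. Where $|r|\geq4$ we have $6\chi\leq6e^{-4}\leq\frac18$. So for large $T$,
\[
E\leq C\int\varphi\beta_1(r)+C\cZ.
\]
Now $1\leq|\nabla r|^2+Q_+$ and $\beta_1(r)Q_+\leq C\chi^2P_+$, which gives
\[
E\leq C\int\varphi\beta_1(r)|\nabla r|^2+C\cZ.
\]
The function $\beta_1-\beta_2$ has a compactly supported primitive $B$. Hence
\[
\int\varphi(\beta_1-\beta_2)(r)|\nabla r|^2=-\int\varphi B(r)\big(\Delta r+q\cdot\nabla r\big)\leq C\Sigma.
\]
Altogether,
\begin{equation}\label{step1}
E\leq C\sum_{i=1}^d\int\varphi\beta_2(r)(\partial_ir)^2+C\Sigma+C\cZ.
\end{equation}
By symmetry it suffices to treat $i=1$. We use slices parallel to the first two axes, and write
\[
N(z)=\int\varphi\beta_2(r)(\partial_1r)^2\,dx',\qquad\sigma(z)=\int\varphi\beta_2(r)(G+|q|)\,dx'.
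\]
Note that $\int\sigma\,dz\leq C\Sigma$.

\emph{Step 2: good slices.} Take a good slice. Let $U$ be a component of $\{v<v_*/2\}$ in it that meets $[-R,R]^2$, and choose $x'_U\in U$. Let $\tau=(-\partial_2r,\partial_1r)$. The planar vector field $\beta_2(r)\tau$ is divergence free, and its restriction to $U$ has compact support in $U$. Therefore
\[
0=\int_U\beta_2(r)\,\tau\cdot\nabla'\Big(\varphi\,(x'-x'_U)\cdot\tau\Big)dx'
=\int_U\beta_2(r)\Big[\varphi|\tau|^2+(x'-x'_U)\cdot(\tau\cdot\nabla')(\varphi\tau)\Big]dx'.
\]
As $U$ has diameter at most $\ell$, it follows that
\[
\int_U\varphi\beta_2(r)|\tau|^2\,dx'\leq C\ell\int_U\varphi\beta_2(r)(G+|q|)\,dx'.
\]
Summing over $U$, we conclude that in every good slice
\begin{equation}\label{step2}
N(z)\leq C\ell\sigma(z)+C\int_{\R^2\setminus[-R,R]^2}\varphi\,dx'.
\end{equation}

\emph{Step 3: the remaining slices.} This step is needed only when $d\geq3$. Let $B_2$ be a primitive of $\beta_2$, so that $N=\int\varphi\,\partial_1r\,\partial_1B_2(r)\,dx'$. For $k\geq3$, differentiate in $x_k$ and integrate by parts in $x_1$. This gives
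\[
\partial_kN=\int\beta_2(r)\Big[\partial_k(\varphi\,\partial_1r)\,\partial_1r-\partial_1(\varphi\,\partial_1r)\,\partial_kr\Big]dx',
\]
and so $|\nabla N|\leq C\sigma$. Let $\Gamma$ be one of the cubes in Definition~\ref{def:good}, and let $\Gamma'$ be the set of $z\in\Gamma$ that give good slices. Since $|\Gamma'|\geq|\Gamma|/2$, the $L^1$ Poincar\'e inequality yields
\[
\int_\Gamma N\,dz\leq2\int_{\Gamma'}N\,dz+C\ell\int_\Gamma\sigma\,dz.
\]

We insert \eqref{step2} and sum over the cubes. Everything outside $[-R,R]^d$ contributes $\cN$, so in every dimension
\[
\int\varphi\beta_2(r)(\partial_1r)^2\leq C\ell\Sigma+\cN.
\]
Combining this with \eqref{step1} and \eqref{Sigma},
\[
E\leq C\ell\sqrt{E\cZ}+CT^{-\gamma}E+C\cZ+\cN.
\]
For large $T$, Young's inequality now gives $E\leq C\ell^2\cZ+\cN$.\qed

\section{Proof of Theorem~\ref{thm:slfvs}}\label{sec:slfvs}

\subsection{Majority voting with coalescence}

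The first statement follows from the duality of \citet[Section~3.1]{EFP}. For almost every $x$, the expectation of $w_t(x)$ is the probability that the root of a finite system of branching and coalescing lineages votes $1$. The leaves vote according to $w_0$, and each individual either copies one vote or takes the majority of three.

Condition on the lineages, which are independent of $\xi$. The vote at the root is then an increasing Boolean function of finitely many $\xi_i$, and it is reversed when all the $\xi_i$ are reversed. Its mean $F(p)$ therefore satisfies $F(\frac12)=\frac12$. We now follow the classical argument of \citet{MS}. Russo's formula and the Efron--Stein inequality give
\[
p(1-p)F'(p)\geq F(p)\big(1-F(p)\big).
\]
Thus $\log\frac F{1-F}-\log\frac p{1-p}$ is nondecreasing in $p$, and it vanishes at $\frac12$. So $F(p)\geq p$ for $p\geq\frac12$. Averaging over the lineages proves the first statement.

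\subsection{Comparison with the Allen--Cahn equation}

We drop the index $n$. Let $v$ solve \eqref{AC} with the same initial condition as $w$. For a random field $g$ whose law is invariant under $h\Z^d$, write $\|g\|$ for the average of $\E|g(x)|$ over a cell. This norm is translation invariant, so it is not increased by convolution with a probability measure.

Let $k=|B_\rho|^{-1}\mathbf 1_{B_\rho}$, and let $\mathcal K$ denote convolution with $k$. Put
\[
\mathcal A=s^{-1}(\mathcal K^2-\mathrm{Id}),\qquad\mathcal Q_t=e^{t\mathcal A}.
\]
At an event, $\alpha$ has mean $\bar w+sf(\bar w)$. The drift of $w$ is therefore $\mathcal Aw+\mathcal Kf(\mathcal Kw)$, and
\begin{equation}\label{mild}
w_t=\mathcal Q_tw_0+\int_0^t\mathcal Q_{t-t'}\mathcal Kf(\mathcal Kw_{t'})\,dt'+M_t,
\end{equation}
where $M_t$ is a stochastic integral against the compensated events.

An event centred at $y$ changes $w$ by at most $u\mathbf 1_{B_\rho(y)}$. Hence
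\[
\E[M_t(x)^2]\leq\frac us\,|B_\rho|\int_0^t\|\mathcal Q_{t'}k\|_{L^2}^2\,dt'.
\]
Since $1-\hat k(\lambda)^2\geq c\min\{\rho^2|\lambda|^2,1\}$, Plancherel's theorem gives
\[
|B_\rho|\,\|\mathcal Q_{t'}k\|_{L^2}^2\leq C(1+t'/s)^{-d/2}.
\]
As $d\geq2$, we conclude that
\begin{equation}\label{noise}
\|M_t\|^2\leq Cu\log(2+t/s).
\end{equation}

Next suppose that $\|g(\cdot+y)-g\|\leq\Theta|y|$ for all $y$. Then $\|\mathcal Kg-g\|\leq\Theta\rho$. Let $\tilde g$ be a mollification of $g$ on the scale $\rho^{1/2}$. Then $\|\tilde g-g\|\leq C\Theta\rho^{1/2}$. Because $\rho^2=(d+2)s$, Taylor's theorem gives
\[
\|(\mathcal A-\Delta)\tilde g\|\leq C\rho^2\|\nabla^4\tilde g\|\leq C\Theta\rho^{1/2}.
\]
It follows that
\begin{equation}\label{semi}
\|\mathcal Q_tg-e^{t\Delta}g\|\leq C(1+t)\Theta\rho^{1/2}.
\end{equation}
The hypothesis on $g$ holds for $w_0$ with $\Theta=C$. By \eqref{upper} and $|f'|\leq1$, it holds for $v(t)$ and for $f(v(t))$ with $\Theta=Ce^{t/2}$.

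Subtract the mild form of \eqref{AC} from \eqref{mild}. Using \eqref{noise}, \eqref{semi} and Gronwall's inequality, we obtain
\[
\|w_t-v(t)\|\leq Ce^{Ct}\Big(s^{1/4}+\sqrt{u\log(2+t/s)}\Big).
\]
At $t=t_n$ the right hand side is at most $Ce^{Ct_n}\delta_n^{1/4}$ for large $n$, and this tends to zero. By Theorem~\ref{thm:main}, $\|1-v(t_n)\|\to0$. This proves the second statement.\qed

\end{document}
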